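\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corD}{Corollary D$'$}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Measure rigidity without an entropy assumption for algebraic actions on totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a zero-entropy action of $\Z^2$ by automorphisms of a totally disconnected compact Abelian group. We prove that every mixing invariant measure is a translate of the Haar measure of a closed invariant subgroup. Nothing is assumed about the entropy of the measure. This settles the positive-characteristic analogue of Furstenberg's $\times2,\times3$ problem for mixing measures. In fact mixing can be replaced by a much weaker condition, ergodicity along the powers of the relevant primes.

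For actions of $\Z^d$ with $d\geq3$ this classification fails. We show instead that, for every non-trivial mixing measure on a zero-entropy group shift, the entropy of a cube of side $L$ has order exactly $L^r$ for an integer $r$ between $1$ and $d-1$.

Both results come from an inequality for random vectors over a finite Abelian group. If the entropy of such a vector accumulates in small increments, then a sum of a fixed number of pairwise independent copies of it has substantially more entropy than one copy.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a compact metrizable Abelian group, and let $\alpha$ be an action of $\Z^d$ on $X$ by continuous automorphisms. This is called an \textbf{algebraic action}. It is \textbf{irreducible} if every proper closed invariant subgroup is finite. All measures in this paper are Borel probability measures. An invariant measure is \textbf{algebraic} if it is a translate of the Haar measure of a closed invariant subgroup.

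We are concerned with totally disconnected $X$. The basic examples are the \textbf{group shifts}: closed subgroups $X\leq F^{\Z^d}$, with $F$ a finite Abelian group, that are invariant under the shifts
\[(\alpha^nx)(t):=x(t+n).\]

Furstenberg~\cite{Fur} asked whether Lebesgue measure is the only non-atomic measure on the circle invariant under multiplication by $2$ and by $3$. Rudolph~\cite{Rud} proved this for ergodic measures of positive entropy. Irreducible group shifts with $d\geq2$ are the counterparts of this system in positive characteristic. Kitchens and Schmidt~\cite{KS92} found that they can carry ergodic non-atomic measures other than Haar measure, built from subgroups that are invariant under a sublattice of $\Z^d$; see also~\cite{Sch,Ein04}. Those measures are not mixing. This leaves the following problem.
\begin{quote}
Is Haar measure the only non-atomic mixing invariant measure of an irreducible algebraic $\Z^d$-action, $d\geq2$, on a totally disconnected group?
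\end{quote}
Einsiedler~\cite{Ein04,Ein05} proved the analogue of Rudolph's theorem, which gives a positive answer when some $\alpha^n$ has positive entropy for the measure. We give a positive answer in general.

\subsection{Three examples}

\begin{ex}\label{ex:three}
Ledrappier's group shift~\cite{Led} consists of those $x\in\F_2^{\Z^2}$ such that
\[x(t)+x(t+e_1)+x(t+e_2)=0\quad\forall t.\]
Since squaring is additive in characteristic $2$, this equation still holds when $e_1$ and $e_2$ are multiplied by $2^k$. So for every invariant $\mu$ and every character $\chi$,
\[\widehat\mu(\chi):=\int\chi\,d\mu=\int\chi\cdot(\chi\circ\alpha^{2^ke_1})\,d\mu .\]
If $\mu$ is mixing then the right-hand side tends to $\widehat\mu(\chi)^2$. Hence every Fourier coefficient is $0$ or $1$, and $\mu$ is algebraic. This case of the problem is due to Silberger~\cite{Sil}. \hfill$\lhd$
\end{ex}

\begin{ex}\label{ex:four}
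Now take an equation with four terms, such as
\[x(t)+x(t+e_1)+x(t+e_2)+x(t+2e_1+2e_2)=0 .\]
Dilating by $2^k$ and passing to a limit, a mixing measure $\mu$ gives four \emph{pairwise} independent samples from $\mu$ whose sum is zero. This does not by itself make $\mu$ algebraic. For instance, choose a vector in $\F_2^4$ to be zero with probability $1/3$, and to be each vector of weight two with probability $1/9$. Its coordinates are pairwise independent and sum to zero, and each equals $1$ with probability $1/3$. \hfill$\lhd$
\end{ex}

\begin{ex}\label{ex:product}
Let $Y\leq\F_2^{\Z^3}$ be defined by
\[y(t+e_2)=y(t)+y(t+e_1),\qquad y(t+e_3)=y(t)+y(t+e_1)+y(t+2e_1).\]
Its Haar measure is mixing, because $u$, $1+u$ and $1+u+u^2$ are multiplicatively independent in $\F_2(u)$. The restrictions of its elements to a cube of side $L$ form a vector space of dimension $O(L)$. So the pointwise products $yy'$, for $y,y'\in Y$, generate a group shift $X$ for which that dimension is $O(L^2)$. Thus $X$ has zero entropy. If $y$ and $y'$ are independent and Haar distributed, then the law of $yy'$ is mixing. It is not algebraic, since each coordinate equals $1$ with probability $1/4$. This use of pointwise products follows Bhattacharya~\cite{Bha}. \hfill$\lhd$
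\end{ex}

\subsection{Invariant measures}

Our proofs use only the following consequence of mixing.

\begin{dfn}
Let $p$ be a prime. An invariant measure $\mu$ is \textbf{$p$-ergodic} if there are probability distributions $\rho_1,\rho_2,\ldots$ on the non-negative integers such that
\begin{equation}\label{eq:perg}
\sum_k\rho_j(k)\,\mu\big(A\cap\alpha^{-p^kn}B\big)\longrightarrow\mu(A)\mu(B)\quad\hbox{as }j\to\infty
\end{equation}
for all Borel sets $A,B$ and all $n\neq0$. It is \textbf{Frobenius ergodic} if it is $p$-ergodic for every prime $p$ that is the order of a character of $X$.
\end{dfn}

This holds if $\mu$ is mixing, or if it is mixing only along a subsequence of the times $p^kn$, the same subsequence for all $n$. Taking Ces\`aro averages, it also holds if the spectral measures of all mean-zero functions are carried by those $\theta\in(\R/\Z)^d$ for which each $n\cdot\theta$, $n\neq0$, is normal to base $p$. So, as a property of abstract measure-preserving systems, (\ref{eq:perg}) does not even imply weak mixing: almost every circle rotation has it.

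\begin{thmA}
Let $\alpha$ be an algebraic $\Z^d$-action on a totally disconnected group $X$. Assume that its restriction to some subgroup of $\Z^d$ of rank two has zero topological entropy. Then every Frobenius ergodic invariant measure is algebraic and mixing. In particular, every mixing invariant measure is algebraic.
\end{thmA}

For $d=2$ this covers all zero-entropy actions. Example~\ref{ex:product} shows that `rank two' cannot be replaced by `rank three'.

\begin{corA}
For an irreducible algebraic $\Z^d$-action on a totally disconnected group, with $d\geq2$, every Frobenius ergodic invariant measure is Haar measure or a point mass.
\end{corA}

The main step is to exclude measures for which the individual maps $\alpha^n$ have zero entropy. This can be done in every dimension, and in a more precise form. For a measure $\mu$ on a group shift and a finite $E\subset\Z^d$, let $H_\mu(E)$ be the Shannon entropy of $x|_E$. Let $B_L:=\{0,\ldots,L-1\}^d$.

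\begin{thmB}
Let $X\leq F^{\Z^d}$ be a group shift of zero topological entropy. There is a $c>0$ such that the following hold for every Frobenius ergodic invariant measure $\mu$ that is not a point mass.
\begin{itemize}
\item[(1)] $h_\mu(\alpha^n)\geq c$ for every $n\neq0$.
\item[(2)] There are an integer $r\in\{1,\ldots,d-1\}$ and a constant $C$, both depending on $\mu$, such that
\[C^{-1}L^r\leq H_\mu(B_L)\leq CL^r\quad\forall L\geq1.\]
\end{itemize}
\end{thmB}

For linear cellular automata, a hypothesis in one direction is enough.

\begin{thmC}
Let $\sigma$ be the shift on $\F_p^{\Z}$, and let $\Phi=\sum_ic_i\sigma^i$ be a finite sum with at least two non-zero coefficients $c_i\in\F_p$. Let $\mu$ be invariant under $\sigma$ and $\Phi$, and $p$-ergodic for the $\Z$-action of $\sigma$. Then $\mu$ is the uniform Bernoulli measure or a point mass.
\end{thmC}

Host, Maass and Mart\'{\i}nez~\cite{HMM}, Pivato~\cite{Piv05} and Sablik~\cite{Sab} proved rigidity theorems for such automata under a positive-entropy assumption. In~\cite{Piv08}, Pivato replaced that assumption by a form of multiple mixing. A recent preprint~\cite{OAI} asserts that a single mixing transformation is mixing of all orders, and together with~\cite{Piv08} this would give Theorem C for mixing measures. We do not use that result. Its analogue for $\Z^2$-actions fails in Example~\ref{ex:three}, and it gives no information under the hypothesis~(\ref{eq:perg}).

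\subsection{Sums of pairwise independent random vectors}

Let $F$ and $F'$ be finite Abelian groups. Call a homomorphism $\pi:F^m\to F'$ \textbf{separating} if its kernel contains no vector with exactly one non-zero coordinate. The sum map $F^m\to F$ is an example.

\begin{thmD}
For every $F$ and $m\geq2$ there is a $c=c(F,m)>0$ for which the following holds. Let $\xi=(\xi_1,\ldots,\xi_N)$ be a random element of $F^N$, and let
\[\kappa:=\big|\{t\,:\,H(\xi_t\mid\xi_1,\ldots,\xi_{t-1})\geq c\}\big|.\]
Let $\xi^1,\ldots,\xi^m$ be pairwise independent copies of $\xi$, let $\pi$ be a separating homomorphism on $F^m$, and set $\eta_t:=\pi(\xi^1_t,\ldots,\xi^m_t)$. Then
\[H(\eta_1,\ldots,\eta_N)\geq\tfrac32H(\xi)-\kappa\,m\log|F| .\]
\end{thmD}

\begin{corD}
If a stationary $F$-valued process has entropy less than $c(F,m)$, and has $m$ pairwise independent copies whose sum is zero, then it is almost surely periodic.
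\end{corD}

For $m=3$, results of this kind were obtained by Ryzhikov and by de la Rue, and extended to all continuous local rules by Janvresse and de la Rue; see~\cite{JR} and the references there. The proof in~\cite{JR} shows that all occurring words of a given length have comparable probabilities. Independent repetitions of the distribution in Example~\ref{ex:four} show that this is false for $m=4$.

The idea behind Theorem D is to reveal the copies together, one coordinate at a time. At a step of small entropy, each copy can almost always be predicted from its own past. By pairwise independence, when one copy is in doubt the others are very likely to be predictable. Then $\eta_t$ identifies the value of the doubtful copy. So, given $\eta$, such a step adds much less entropy to the whole family than it adds to a single copy.

\subsection{Outline of the paper}

Section~\ref{sec:back} collects some elementary facts. Section~\ref{sec:sums} proves Theorem D. Section~\ref{sec:growth} applies it to dilates of the equations of a group shift, and so proves Theorem B. Section~\ref{sec:rigid} proves Theorems A and C. Section~\ref{sec:ques} records two questions.

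\section{Group shifts and entropy}\label{sec:back}

A Laurent polynomial $f=\sum_nf_nu^n\in\Z[u_1^{\pm1},\ldots,u_d^{\pm1}]$ acts on $F^{\Z^d}$ by
\[(fx)(t):=\sum_nf_nx(t+n).\]
Its \textbf{Newton polytope} is the convex hull of $\{n:f_n\neq0\}$. The Newton polytope of a product is the sum of those of the factors, and each vertex coefficient of the product is a product of vertex coefficients of the factors. A group shift $X$ has zero topological entropy if the group $X_L$ of restrictions $x|_{B_L}$ satisfies $\log|X_L|=o(L^d)$.

\begin{lem}\label{lem:f}
A zero-entropy group shift is annihilated by a non-zero Laurent polynomial with coefficients in $\{0,1,-1\}$.
\end{lem}

\begin{proof}
If $F$ is a sum of $s$ cyclic groups, then there are at most $|X_L|^s$ homomorphisms $X_L\to F$. For large $L$ this is less than $2^{L^d}$. So two different subsets $E\subseteq B_L$ give the same map $x\mapsto\sum_{n\in E}x(n)$ on $X$. Subtract the corresponding polynomials and use shift-invariance.
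\end{proof}

All logarithms are natural. We use the standard properties of conditional entropy, including its continuity along increasing sequences of $\sigma$-algebras. For a stationary finite-valued random field $x$ on $\Z^r$, the entropy per site equals
\begin{equation}\label{eq:rate}
\inf_LL^{-r}H\big(x|_{\{0,\ldots,L-1\}^r}\big)=H\big(x(0)\ \big|\ x(n),\ n\prec0\big),
\end{equation}
where $\prec$ is the lexicographic order. A transformation is \textbf{totally ergodic} if all its non-zero powers are ergodic.

\begin{lem}\label{lem:bounded}
If a stationary finite-valued process on $\Z$ has bounded block entropies, then it is almost surely periodic. If it is also totally ergodic, then its law is a point mass.
\end{lem}

\begin{proof}
For a non-atomic measure, the largest mass of a cylinder on $[-N,N]$ tends to zero, by compactness, so the block entropies tend to infinity. By concavity of entropy, the law of our process therefore has no non-atomic part. Each atom is a periodic sequence, by stationarity. A periodic sequence is fixed by a power of the shift, so under total ergodicity it has mass $0$ or $1$.
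\end{proof}

Frobenius ergodicity passes to quotients by closed invariant subgroups, and to the restriction of the action to a subgroup of $\Z^d$. Taking $A=B$ to be $\alpha^n$-invariant in~(\ref{eq:perg}) shows that, for a $p$-ergodic measure, \emph{every $\alpha^n$ with $n\neq0$ is totally ergodic}. We use these facts without further comment.

\section{The entropy inequality}\label{sec:sums}

Theorem D follows by summing an estimate for a single step.

\begin{prop}\label{prop:step}
For every $F$ and $m\geq2$ there is a $c>0$ for which the following holds. Let $(Y_i,\zeta_i)$, $1\leq i\leq m$, be pairwise independent and identically distributed pairs of finite-valued random variables, with $\zeta_i\in F$. Write $Y:=(Y_i)_i$ and $\zeta:=(\zeta_i)_i$, and let $\pi$ be separating. If $h:=H(\zeta_1\mid Y_1)<c$, then
\[H\big(\zeta\mid Y,\pi(\zeta)\big)\leq h/2.\]
\end{prop}

\begin{proof}
If $h=0$ then $\zeta$ is a function of $Y$, so assume $0<h<1$. We show that the left-hand side is $o(h)$ as $h\to0$, at a rate depending only on $m$ and $|F|$.

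\medskip
\emph{Step 1: prediction.}\quad Let $\zeta_i'$ be a most likely value of $\zeta_i$ given $Y_i$, with ties broken by the same rule for each $i$. Set
\[A_i:=\{\zeta_i\neq\zeta_i'\},\qquad q_i:=\P(A_i\mid Y_i),\qquad\eps:=\E q_1.\]
A distribution whose largest atom is $1-q$ has entropy at least $-\log(1-q)\geq q$. Also $H(1_{A_1}\mid Y_1)\leq h$. Hence
\begin{equation}\label{eq:two}
\eps\leq h\qquad\hbox{and}\qquad\E\big[q_1\log(1/q_1)\big]\leq h.
\end{equation}
Let $D$ be the event that at least two of the $A_i$ occur. Pairwise independence gives $\P(D)\leq m^2h^2$.

\medskip
\emph{Step 2: a single error.}\quad Let $W:=(Y,\pi(\zeta))$ and $\zeta':=(\zeta_i')_i$. The event $S:=\{\pi(\zeta)\neq\pi(\zeta')\}$ is determined by $W$. Since $\pi$ is separating, we have $\zeta=\zeta'$ outside $S\cup D$. On $S\setminus D$ exactly one of the events $A_i$ occurs; call its index $J$. The restriction of $\pi$ to each coordinate subgroup is injective, so on $S\setminus D$ the vector $\zeta$ is determined by $W$ and $J$. Revealing $1_D$ first, we obtain
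\begin{equation}\label{eq:split}
H(\zeta\mid W)\leq H(1_D)+\P(D)\,m\log|F|+\P(S\setminus D)\,H_{S\setminus D}(J\mid W),
\end{equation}
where the last entropy is computed after conditioning on the event $S\setminus D$. The first two terms are $O(h^2\log(1/h))$ as $h\to0$.

\medskip
\emph{Step 3: locating the error.}\quad On $S\setminus D$ we have $q_J>0$ almost surely, and the probability vector $(q_i/\sum_jq_j)_i$ is determined by $W$. By Gibbs' inequality, the last term of~(\ref{eq:split}) is at most
\[\E\Big[1_{S\setminus D}\log\frac{\sum_jq_j}{q_J}\Big]\leq\sum_i\E\Big[1_{A_i}\log\Big(1+\frac{\sum_{j\neq i}q_j}{q_i}\Big)\Big].\]
For $j\neq i$, pairwise independence gives $\E(q_j\mid Y_i,\zeta_i)=\eps$. Apply Jensen's inequality to the $i^{\rm th}$ summand conditionally on $(Y_i,\zeta_i)$, and then condition on $Y_i$. The sum is at most
\begin{equation}\label{eq:main}
m\,\E\big[q_1\log(1+m\eps/q_1)\big],
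\end{equation}
where the integrand is $0$ if $q_1=0$.

On the event $\{q_1>\sqrt h\}$ the logarithm is at most $m\sqrt h$. So this event contributes at most $m^2h^{3/2}$ to~(\ref{eq:main}). For the complementary event, (\ref{eq:two}) gives
\[\E\big[q_11_{\{q_1\leq\sqrt h\}}\big]\leq\frac{2h}{\log(1/h)}.\]
By the inequality $\log(1+y)\leq\sqrt y$ and Cauchy--Schwarz, its contribution to~(\ref{eq:main}) is at most
\[m\,\E\big[\sqrt{m\eps q_1}\,1_{\{q_1\leq\sqrt h\}}\big]\leq mh\sqrt{\frac{2m}{\log(1/h)}}.\]
All of these bounds are $o(h)$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Take $c$ from Proposition~\ref{prop:step}. Write $\Xi_t:=(\xi_t^1,\ldots,\xi_t^m)$ and $h_t:=H(\xi_t\mid\xi_{<t})$, where the subscript $<t$ denotes the list of earlier coordinates. Since $\eta_t$ is a function of $\Xi_t$ for every $t$,
\[H(\Xi_t\mid\Xi_{<t})\leq H(\eta_t\mid\eta_{<t})+H(\Xi_t\mid\Xi_{<t},\eta_t).\]
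If $h_t<c$, then Proposition~\ref{prop:step}, applied to the pairs $(\xi^i_{<t},\xi^i_t)$, bounds the last term by $h_t/2$. For the other $\kappa$ values of $t$ we bound it by $m\log|F|$. Summing over $t$ gives
\[2H(\xi)=H(\xi^1,\xi^2)\leq H(\xi^1,\ldots,\xi^m)\leq H(\eta)+\tfrac12H(\xi)+\kappa\,m\log|F|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary D$'$]
The numbers $h_t$ decrease to the entropy of the process, so $\kappa$ is bounded independently of $N$. Since $\eta=0$, Theorem D shows that the block entropies are bounded. Now apply Lemma~\ref{lem:bounded}.
\end{proof}

\section{Growth of entropy}\label{sec:growth}

\subsection{Dilating the equations}

In this subsection $X\leq F^{\Z^d}$ is a non-zero group shift of zero entropy, and $p^eF=0$ for some prime $p$ and some $e\geq1$. The next lemma is a form of the dilation in Example~\ref{ex:three}, which goes back to~\cite{Led}.

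\begin{lem}\label{lem:dilate}
There are a finite set $S\subset\Z^d$ with $|S|\geq2$ and a separating homomorphism $\pi$ on $F^S$ such that
\[\pi\big((x(t+p^ks))_{s\in S}\big)=0\qquad\forall x\in X,\ t\in\Z^d,\ k\geq0.\]
\end{lem}

\begin{proof}
Take $f$ from Lemma~\ref{lem:f}. It has at least two terms, because $X\neq0$. Let $g:=f^{p^{e-1}}$, and let $P$ be its Newton polytope. The vertex coefficients of $g$ are $\pm1$.

Write $u^{p^k}$ for $(u_1^{p^k},\ldots,u_d^{p^k})$. We have $f(u^{p^k})\equiv f^{p^k}$ modulo $p$. Raising this to the power $p^{e-1}$ gives
\[g(u^{p^k})\equiv f^{p^{k+e-1}}\pmod{p^e}.\]
So $g(u^{p^k})$ annihilates $X$ for every $k$.

Let $S:=(d+1)P\cap\Z^d$ and $S':=dP\cap\Z^d$, and define $\pi:F^S\to F^{S'}$ by
\[\pi(y)(a):=\sum_ng_n\,y(a+n).\]
If $y(s)=x(t+p^ks)$, then $\pi(y)(a)=(g(u^{p^k})x)(t+p^ka)=0$.

To see that $\pi$ is separating, let $y$ be non-zero at exactly one point $s\in S$. By Carath\'eodory's theorem, $s$ is a non-negative combination of at most $d+1$ vertices of $P$, with total weight $d+1$. Some vertex $v$ has weight at least $1$. Then $s-v\in S'$, and $\pi(y)(s-v)=\pm y(s)\neq0$.
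\end{proof}

\begin{prop}\label{prop:count}
There are $c,C_0>0$, depending only on the group shift $X$, such that the following holds. If $\mu$ is $p$-ergodic and $E=\{t_1,\ldots,t_N\}$ is any enumerated finite subset of $\Z^d$, then
\[H_\mu(E)\leq C_0\,\big|\{i\,:\,H\big(x(t_i)\mid x(t_1),\ldots,x(t_{i-1})\big)\geq c\}\big|.\]
\end{prop}

\begin{proof}
Take $S$ and $\pi$ from Lemma~\ref{lem:dilate}. Let $\lambda_k$ be the joint law under $\mu$ of the vectors
\[\xi^s:=\big(x(t_i+p^ks)\big)_{i=1}^N,\qquad s\in S.\]
These are distributions on one finite set, so the averages $\sum_k\rho_j(k)\lambda_k$ converge to some $\lambda$ along a subsequence of $j$.

Under $\lambda$, each $\xi^s$ has the law of $x|_E$, by invariance. For $s\neq s'$, the vectors $\xi^s$ and $\xi^{s'}$ are independent, by~(\ref{eq:perg}) with $n=s'-s$. Finally, $\pi((\xi_i^s)_s)=0$ almost surely for every $i$, since this holds under every $\lambda_k$. So Theorem D applies with $\eta=0$, and we may take $c:=c(F,|S|)$ and $C_0:=|S|\log|F|$.
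\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
\emph{Step 1.}\quad The decomposition of $F$ into its primary parts $F_p$ gives a decomposition of $X$ into zero-entropy group shifts $X_p\leq F_p^{\Z^d}$. The marginals $\mu_p$ of $\mu$ satisfy
\[\max_pH_{\mu_p}(E)\leq H_\mu(E)\leq\sum_pH_{\mu_p}(E).\]
At least one $\mu_p$ is not a point mass, and each such $\mu_p$ is $p$-ergodic. It suffices to prove the theorem for these marginals, and then to take the least of their constants $c$ and the greatest of their exponents $r$. So assume that $F$ is a $p$-group, and take $c$ and $C_0$ from Proposition~\ref{prop:count}.

\medskip
\emph{Step 2.}\quad Let $n\neq0$, and suppose that the process $(x(in))_{i\in\Z}$ has entropy less than $c$. Apply Proposition~\ref{prop:count} with $t_i=in$. The number of indices counted there is bounded independently of $N$, so this process has bounded block entropies. It is totally ergodic, so Lemma~\ref{lem:bounded} shows that $x(0)$ is almost surely constant. Then $\mu$ is a point mass, contrary to hypothesis. Hence the process has entropy at least $c$, which proves (1).

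\medskip
\emph{Step 3.}\quad For non-empty $I\subseteq\{1,\ldots,d\}$, let $h_I$ be the entropy per site of the restriction of $x$ to the coordinate sublattice $\Z^I$. Let
\[r:=\max\{|I|:h_I>0\}.\]
Step 2 gives $r\geq1$. Since $X$ has zero topological entropy, $r\leq d-1$. If $I$ attains the maximum, then~(\ref{eq:rate}) gives $H_\mu(B_L)\geq h_IL^r$.

For the upper bound, use~(\ref{eq:rate}) again to choose an integer $K$ such that, whenever $|I|=r+1$,
\[H\big(x(0)\ \big|\ x(n)\ \hbox{for}\ n\in\Z^I,\ n\prec0,\ \|n\|_\infty\leq K\big)<c.\]
Enumerate $B_L$ lexicographically. Suppose that $t\in B_L$ has $r+1$ coordinates in $[K,L-K)$, indexed by $I$. Then all the sites $t+n$, with $n$ as in the last display, lie in $B_L$ and precede $t$. So $t$ is not counted in Proposition~\ref{prop:count}. Every other site has at least $d-r$ coordinates outside $[K,L-K)$. Therefore
\[H_\mu(B_L)\leq C_0\binom dr(2K)^{d-r}L^r.\qedhere\]
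\end{proof}

\section{Rigidity}\label{sec:rigid}

It remains to show that a character with non-zero Fourier coefficient generates a process with very little entropy. This part of the argument uses methods from the positive-entropy theory. The next lemma is a Fourier version of an argument about conditional measures found in~\cite{Rud,KS00,HMM,Ein04}. The polygon argument after it is an instance of the relation between entropy and half-spaces studied in~\cite{KS00,EW}.

\begin{lem}\label{lem:cond}
Let $T$ be an automorphism of a compact metrizable Abelian group $X$, and let $\mu$ be invariant and totally ergodic for $T$. Let $K\leq X$ be a closed subgroup such that $TK=K$ and every character of $K$ has a finite $T$-orbit. If $\chi\in\widehat X$ and $\widehat\mu(\chi)\neq0$, then $\chi(x)$ agrees $\mu$-almost everywhere with a measurable function of $x+K$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the $\sigma$-algebra lifted from $X/K$, and let
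\[\psi_\chi:=\overline\chi\cdot\E_\mu(\chi\mid\mathcal A).\]
This function is unchanged if $\chi$ is multiplied by a character of $X/K$, so it depends only on $\chi|_K$. Also $\psi_\chi\circ T=\psi_{\chi\circ T}$. Hence $\psi_\chi$ is invariant under a non-zero power of $T$, and so equals a constant $a$. Integrating the identity $\E_\mu(\chi\mid\mathcal A)=a\chi$ gives $\widehat\mu(\chi)=a\widehat\mu(\chi)$. Thus $a=1$.
\end{proof}

\subsection{Proof of Theorem A}

\begin{prop}\label{prop:small}
Let $X\leq(\Z/q\Z)^{\Z^2}$ be a zero-entropy group shift. Let $\mu$ be an invariant measure for which every $\alpha^n$, $n\neq0$, is ergodic. If
\[\int e^{2\pi ix(0)/q}\,d\mu(x)\neq0,\]
then $H_\mu(B_L)=o(L)$.
\end{prop}

\begin{proof}
Take $f$ from Lemma~\ref{lem:f}, and multiply it by $(u_1^{-1}+u_1)(u_2^{-1}+u_2)$ and by a suitable monomial. We may then assume that its Newton polygon $P$ contains $0$ in its interior, and that its vertex coefficients are $\pm1$. Write
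\[P=\{y\in\R^2:\ell_j(y)\leq b_j\ \hbox{for}\ j=1,\ldots,s\},\]
with one inequality for each edge. Here each $\ell_j$ is a linear form mapping $\Z^2$ onto $\Z$, and each $b_j$ is a positive integer. The $i^{\rm th}$ edge is a segment $[v_i,v_i+a_iw_i]$, where $w_i$ generates $\Z^2\cap\ker\ell_i$ and $a_i\geq1$.

\medskip
\emph{Step 1: half-planes determine $x(0)$.}\quad Fix $i$, and let
\[K_t:=\{x\in X:x(n)=0\ \hbox{whenever}\ \ell_i(n)<t\},\qquad t\in\Z.\]
These subgroups are invariant under $\alpha^{w_i}$. If $x\in K_t$, then $fx=0$ gives a recurrence of order $a_i$ for the values of $x$ on the line $\{\ell_i=t\}$, and its two extreme coefficients are $\pm1$. Hence $|K_t/K_{t+1}|\leq q^{a_i}$. Every character of $K_0$ depends on finitely many coordinates, so it factors through one of the finite groups $K_0/K_t$, and so has a finite $\alpha^{w_i}$-orbit.

Lemma~\ref{lem:cond} now shows that $x(0)$ is almost surely a function of $x|_{\{\ell_i<0\}}$. Setting
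\[D_i(R):=\{n\in\Z^2:\ell_i(n)<0,\ |n|\leq R\},\]
it follows that
\begin{equation}\label{eq:half}
\delta(R):=\max_i\,a_i\,H\big(x(0)\ \big|\ x|_{D_i(R)}\big)\longrightarrow0\quad\hbox{as }R\to\infty.
\end{equation}

\medskip
\emph{Step 2: moving one edge.}\quad For $t\in\Z^s$, let
\[Q(t):=\{n\in\Z^2:\ell_j(n)\leq t_j\ \forall j\}.\]
Fix $R$. Suppose that $t'$ is obtained from $t$ by adding $1$ to $t_i$, and that both lie in $\prod_j[Lb_j,(L+1)b_j]$. We claim that
\begin{equation}\label{eq:edge}
H_\mu(Q(t'))-H_\mu(Q(t))\leq\delta(R)
\end{equation}
once $L$ is large enough in terms of $P$ and $R$. The new sites form a progression $\Sigma:=Q(t')\setminus Q(t)$, with common difference $w_i$, on the line $\{\ell_i=t_i+1\}$.

First, if $n$ and $n+a_iw_i$ lie in $\Sigma$, then all lattice points of $n-v_i+P$ lie in $Q(t')$. To see this, consider each inequality $\ell_j\leq t'_j$.
\begin{itemize}
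\item If $j=i$, or if edge $j$ is adjacent to edge $i$, then $\ell_j$ attains its maximum over $P$ at an endpoint of edge $i$. Our translation moves these endpoints to $n$ and $n+a_iw_i$, which lie in $Q(t')$.
\item For any other $j$, we have $\ell_j<b_j$ throughout edge $i$. The set $L^{-1}\Sigma$ lies within distance $o(1)$ of that edge, so $t_j'-\ell_j(n)\to\infty$ uniformly over $n\in\Sigma$.
\end{itemize}
Hence $fx=0$ gives an inhomogeneous recurrence of order $a_i$ for $x|_\Sigma$. Its extreme coefficients are $\pm1$, and its inhomogeneous term is determined by $x|_{Q(t)}$. So $x|_\Sigma$ is determined by $x|_{Q(t)}$ together with the values of $x$ at any $a_i$ consecutive sites of $\Sigma$.

Second, the midpoint $y_i$ of edge $i$ satisfies $\ell_j(y_i)<b_j$ for all $j\neq i$. Choose $a_i$ consecutive lattice points of the line $\{\ell_i=t_i+1\}$ within bounded distance of $Ly_i$. For large $L$, each of these points $n$ lies in $\Sigma$ and satisfies $n+D_i(R)\subseteq Q(t)$. Their joint entropy given $x|_{Q(t)}$ is therefore at most $\delta(R)$. This proves~(\ref{eq:edge}).

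\medskip
\emph{Step 3.}\quad One passes from $LP\cap\Z^2$ to $(L+1)P\cap\Z^2$ in $\sum_jb_j$ such moves. By~(\ref{eq:half}) and~(\ref{eq:edge}), the resulting increase in entropy tends to $0$ as $L\to\infty$. So $H_\mu(LP\cap\Z^2)=o(L)$. Since $P$ contains a neighbourhood of $0$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume $X\neq0$. Identify the given subgroup of rank two with $\Z^2$. Let $\chi$ be a non-trivial character with $\widehat\mu(\chi)\neq0$. Since $X$ is totally disconnected, $\chi$ has finite order $q$, so $\chi=e^{2\pi i\phi/q}$ for a continuous homomorphism $\phi:X\to\Z/q\Z$. The map
\[x\mapsto\big(\phi(\alpha^nx)\big)_{n\in\Z^2}\]
sends $X$ onto a zero-entropy group shift, and sends $\mu$ to a Frobenius ergodic measure $\nu$ on it. Proposition~\ref{prop:small} gives $H_\nu(B_L)=o(L)$. By part (2) of Theorem B, $\nu$ must be a point mass. Thus $\chi$ is constant $\mu$-almost everywhere.

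Let $\Lambda$ be the group of characters that are constant $\mu$-almost everywhere, and let $G\leq X$ be its annihilator. Both are invariant under all of $\Z^d$. Fix $x_0$ in the support of $\mu$. Then $\widehat\mu(\chi)=\chi(x_0)$ for $\chi\in\Lambda$, and we have shown that $\widehat\mu$ vanishes outside $\Lambda$. Hence $\mu$ is the translate by $x_0$ of the Haar measure of $G$.

It remains to check mixing. The functions $x\mapsto\gamma(x-x_0)$, for non-trivial $\gamma\in\widehat G$, form an orthonormal basis of the mean-zero functions in $L^2(\mu)$. The action permutes this basis up to multiplication by roots of unity. If $\gamma\circ\alpha^n=\gamma$ for some $n\neq0$, then the corresponding function is invariant under a power of $\alpha^n$, which contradicts total ergodicity. So $\Z^d$ permutes the non-trivial characters of $G$ freely, and therefore $\mu$ is mixing.
\end{proof}

\begin{proof}[Proof of Corollary A$'$]
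We may assume $X\neq0$. The dual $\widehat X$ is a module over the Noetherian ring $\mathcal R:=\Z[u_1^{\pm1},\ldots,u_d^{\pm1}]$. It is a torsion group, and all its non-zero submodules have finite index. It contains a submodule $\mathcal R/\mathfrak p$ with $\mathfrak p$ prime. This is a finitely generated domain of some characteristic $p>0$ whose proper quotients are finite, so it has transcendence degree at most one over $\F_p$. It is therefore annihilated by a non-zero element of $\F_p[u_1,u_2]$. So the action of $\Z e_1+\Z e_2$ on its dual has zero entropy (see~\cite{Sch}), and the same is true on the finite extension $X$.

By Theorem A, $\mu$ is uniform on a coset of an invariant subgroup $G$. Either $G=X$, or $G$ is finite. In the second case total ergodicity forces $G=0$.
\end{proof}

\subsection{Proof of Theorem C}

\begin{proof}[Proof of Theorem C]
\emph{Step 1.}\quad After composing with a power of $\sigma$, we may assume that $\Phi=\sum_{i=0}^sc_i\sigma^i$ with $s\geq1$ and $c_0c_s\neq0$. If $\mu$ is not uniform, then some non-trivial character has non-zero integral. That character has the form $x\mapsto e^{2\pi i(bx)(0)/p}$ for a non-zero $b\in\F_p[\sigma^{\pm1}]$. The measure $\nu:=b_*\mu$ satisfies the same hypotheses as $\mu$, and $\int e^{2\pi ix(t)/p}\,d\nu\neq0$ for every $t$.

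It suffices to prove that $\nu$ is a point mass. Indeed, $\mu$ is then carried by a coset of the finite group $\ker b$, and total ergodicity makes it a point mass too.

\medskip
\emph{Step 2.}\quad We show that $h_\nu(\sigma)=0$, using the usual entropy calculation for $\Phi$ (compare~\cite{HMM,Sab}). Apply Lemma~\ref{lem:cond} with $T=\sigma$ and the finite group $K=\ker\Phi$. It shows that every $x(t)$ is $\nu$-almost surely a function of $\Phi x$. The word $x|_{[-L,L+s)}$ and the pair $(\Phi x|_{[-L,L)},\,x|_{[0,s)})$ determine each other. Since $\nu$ is $\Phi$-invariant, this gives
\[H_\nu([-L,L+s))-H_\nu([-L,L))=H\big(x|_{[0,s)}\ \big|\ \Phi x|_{[-L,L)}\big).\]
As $L\to\infty$, the left-hand side tends to $s\,h_\nu(\sigma)$ and the right-hand side tends to $0$.

\medskip
\emph{Step 3.}\quad Let $S:=\{i:c_i\neq0\}$. The homomorphism $\pi(y):=\sum_{i\in S}c_iy_i$ on $\F_p^S$ is separating, and
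\[\pi\big((x(t+p^ki))_{i\in S}\big)=(\Phi^{p^k}x)(t).\]
Fix $N$, and take a limit of averages over $k$ as in the proof of Proposition~\ref{prop:count}. This gives pairwise independent copies $\xi^i$, $i\in S$, of $\xi:=x|_{[0,N)}$. Since $\Phi^{p^k}$ preserves $\nu$ for every $k$, the resulting vector $\eta$ has the same law as $\xi$. Theorem D therefore gives
\[H_\nu([0,N))\leq2\kappa\,|S|\log p.\]
By Step 2, $\kappa$ is bounded independently of $N$. So $\nu$ is a point mass, by Lemma~\ref{lem:bounded}.
\end{proof}

\section{Further questions}\label{sec:ques}

\subsection{Higher rank}

Theorem B restricts the mixing measures on a general zero-entropy group shift, but does not classify them. Example~\ref{ex:product} indicates what a classification would have to allow.

\begin{ques}
For $d\geq3$, is every mixing invariant measure on a zero-entropy group shift the image of the Haar measure of another group shift under an equivariant polynomial map?
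\end{ques}

\subsection{Connected groups}

Our argument needs linear relations with a bounded number of terms at arbitrarily distant sites. For multiplication by $2$ and $3$ on the circle there are no such relations, and our results say nothing about that case.

\begin{ques}
Suppose that a non-atomic measure on $\R/\Z$ is invariant under multiplication by $2$ and $3$, and that its natural extension is a mixing $\Z^2$-system. Must it be Lebesgue measure?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Bha} S.~Bhattacharya. Zero-entropy algebraic $\Z^d$-actions that do not exhibit rigidity. \emph{Duke Math. J.} 116 (2003).

\bibitem{Ein04} M.~Einsiedler. Invariant subsets and invariant measures for irreducible actions on zero-dimensional groups. \emph{Bull. London Math. Soc.} 36 (2004).

\bibitem{Ein05} M.~Einsiedler. Isomorphism and measure rigidity for algebraic actions on zero-dimensional groups. \emph{Monatsh. Math.} 144 (2005).

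\bibitem{EW} M.~Einsiedler and T.~Ward. Entropy geometry and disjointness for zero-dimensional algebraic actions. \emph{J. Reine Angew. Math.} 584 (2005). arXiv:math/0211447.

\bibitem{Fur} H.~Furstenberg. Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation. \emph{Math. Systems Theory} 1 (1967).

\bibitem{HMM} B.~Host, A.~Maass and S.~Mart\'{\i}nez. Uniform Bernoulli measure in dynamics of permutative cellular automata with algebraic local rules. \emph{Discrete Contin. Dyn. Syst.} 9 (2003).

\bibitem{JR} \'E.~Janvresse and T.~de~la~Rue. A class of pairwise-independent joinings. \emph{Ergodic Theory Dynam. Systems} 28 (2008). arXiv:0704.3358.

\bibitem{KS92} B.~Kitchens and K.~Schmidt. Markov subgroups of $(\Z/2\Z)^{\Z^2}$. In \emph{Symbolic dynamics and its applications}, Contemp. Math. 135, Amer. Math. Soc., 1992.

\bibitem{KS00} B.~Kitchens and K.~Schmidt. Isomorphism rigidity of irreducible algebraic $\Z^d$-actions. \emph{Invent. Math.} 142 (2000).

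\bibitem{Led} F.~Ledrappier. Un champ markovien peut \^etre d'entropie nulle et m\'elangeant. \emph{C. R. Acad. Sci. Paris S\'er. A} 287 (1978).

\bibitem{OAI} OpenAI. Rokhlin's multiple-mixing problem for one transformation. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Piv05} M.~Pivato. Invariant measures for bipermutative cellular automata. \emph{Discrete Contin. Dyn. Syst.} 12 (2005).

\bibitem{Piv08} M.~Pivato. Module shifts and measure rigidity in linear cellular automata. \emph{Ergodic Theory Dynam. Systems} 28 (2008). arXiv:0707.1408.

\bibitem{Rud} D.~J. Rudolph. $\times2$ and $\times3$ invariant measures and entropy. \emph{Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem{Sab} M.~Sablik. Measure rigidity for algebraic bipermutative cellular automata. \emph{Ergodic Theory Dynam. Systems} 27 (2007). arXiv:math/0510564.

\bibitem{Sch} K.~Schmidt. \emph{Dynamical systems of algebraic origin}. Progress in Mathematics 128, Birkh\"auser, 1995.

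\bibitem{Sil} S.~Silberger. Subshifts of the three dot system. \emph{Ergodic Theory Dynam. Systems} 25 (2005).

\end{thebibliography}

\end{document}
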